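\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dH}{\dim_{Haus}}
\newcommand{\dT}{\dim_{top}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title{Orbifold Structure of Limits with Bounded Ricci Curvature and Noncollapsed Local Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Gromov-Hausdorff limit of complete $n$-manifolds with bounded Ricci curvature whose local universal covers do not collapse. Let $B\subseteq X$ be the set of points with no neighborhood isometric to a Riemannian orbifold. We prove that $B$ has topological dimension at most $\min\{n-5,\dim X-3\}$. If the sequence collapses, then $B$ has Hausdorff dimension at most $n-5$, and away from the boundary of $X$ at most $\dim X-3$. Naber and Tian obtained these bounds under a two sided bound on the sectional curvature. As a special case, in every dimension a noncollapsed limit with bounded Ricci curvature is a Riemannian orbifold outside a closed set of topological codimension five. Without the assumption on the covers, a limit of Ricci flat four manifolds may have no orbifold point at all.
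\end{abstract}

\section{Introduction}

This paper studies the metric orbifold structure of a limit $(M^n_i,g_i,p_i)\stackrel{GH}{\to}(X,d,p)$ under a two sided Ricci bound. When the sectional curvatures are bounded, $X$ is locally the quotient of a manifold by a group with nilpotent identity component \cite{Fu}, \cite{CFG}. Naber and Tian \cite{NT} used this to prove that $X$ is a Riemannian orbifold outside a closed set of Hausdorff dimension at most $\min\{n-5,\dim X-3\}$. They also treated Ricci bounds in the presence of a lower bound on the conjugate radius. The orbifold points of a general quotient of a manifold were characterized in \cite{LT}.

In these settings the local universal covers converge to a manifold. A much wider class, proposed by Rong \cite{Ro}, asks only that they do not collapse. Fibration and regularity theorems are known in this class when $X$ is regular or when the covers are Reifenberg flat, see \cite{Ro}, \cite{JKX}, \cite{Wa}, and limits of the frame bundles are discussed in \cite{SX}. In general the limit of the covers has singularities of codimension four \cite{CN}, \cite{JN}, which is one dimension too many for the bound of \cite{NT}. Huang and Ozuch \cite{HO} asked whether noncollapsed Einstein limits are orbifolds outside a set of codimension five. For $n=5$ they showed that the nonorbifold points lie in countably many points and nowhere dense subsets of Lipschitz curves.

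We begin with the hypothesis on the covers. Let $V_{-1}(r)$ be the volume of an $r$-ball in hyperbolic $n$-space.

\begin{definition}\label{def_cov}
The sequence $M_i\to X$ has \emph{noncollapsed local covers} if for each $x\in X$ there are $x_i\to x$, $0<\rho<1$ and $v>0$ such that
\[
\operatorname{vol}B_\rho(\tilde x_i)\geq v\,V_{-1}(\rho)
\]
for all large $i$. Here $\tilde x_i$ is a lift of $x_i$ to the universal cover of $B_\rho(x_i)$.
\end{definition}

\begin{definition}
Fix $0<\alpha<1$. A point of a metric space is an \emph{orbifold point} if it has a neighborhood isometric to an open set in a Riemannian orbifold with a $C^{1,\alpha}$ metric. The closed set of all other points of $X$ is denoted by $B$. The \emph{boundary} $\partial X$ is the closure of the set of orbifold points whose local group contains a reflection.
\end{definition}

We write $\dT$ for the covering dimension. A negative bound on a dimension means that the set is empty. The first result covers collapsed and noncollapsed limits alike.

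\begin{theorem}\label{thm_top}
Let $(M^n_i,g_i,p_i)\stackrel{GH}{\to}(X,d,p)$ be complete manifolds with $|\Ric|\leq n-1$ and noncollapsed local covers, and let $m=\dH X$. Then
\[
\dT B\leq\min\{n-5,\,m-3\}.
\]
In particular $X$ is a Riemannian orbifold if $n\leq4$ or $m\leq2$.
\end{theorem}

For $m=n$ this answers the question of \cite{HO} in the sense of topological dimension, for every $n$ and without the Einstein equation. For the Hausdorff dimension we have:

\begin{theorem}\label{thm_haus}
Keep the hypotheses of Theorem \ref{thm_top}.
\begin{enumerate}
\item If $m<n$, then
\[
\dH(B\setminus\partial X)\leq\min\{n-5,\,m-3\},\qquad \dH B\leq\min\{n-5,\,m-2\}.
\]
\item If one can take $v>1/2$ at every point in Definition \ref{def_cov}, then $\dH B\leq\min\{n-5,\,m-3\}$, whatever the value of $m$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem_reg}
If $\nabla\Ric,\dots,\nabla^\kappa\Ric$ are also uniformly bounded, the same proofs give both theorems for orbifolds with $C^{\kappa+1,\alpha}$ metrics. For Einstein manifolds the orbifolds are smooth. Under a sectional curvature bound $v$ can be taken arbitrarily close to $1$, by \cite[Theorem 2.1]{NT}. So part (2) contains the main theorem of \cite{NT}.
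\end{remark}

One would like the Hausdorff bound $\min\{n-5,m-3\}$ with no further condition. We do not prove this in two cases: when $m=n\geq5$, and along $\partial X$ when $3\leq m\leq n-3$. There we reach the bound only for the topological dimension, and our Hausdorff bound is larger by one. In particular the conjecture of \cite{HO} that $B$ is countable for noncollapsed Einstein five manifolds is not settled here.

The paper is arranged as follows. Section \ref{sec_loc} writes $X$ locally as a quotient $Y/G$ of a noncollapsed limit. Section \ref{sec_rem} removes the singular set of $Y$ where it is Reifenberg flat. Section \ref{sec_four} shows that this happens somewhere on every singular set of topological dimension $n-4$. This step needs no isolation theorem for tangent cones, such as the five dimensional one of \cite{HO}. Section \ref{sec_tori} bounds the fixed sets of tori. In contrast with \cite{NT}, the whole identity component of $G$ may now have fixed points, and we control them by a bordism argument. The main theorems are proved in Section \ref{sec_main}. Appendix \ref{sec_app} recalls the analysis of \cite{NT} at the orbifold points of $Y$.

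Three examples indicate the scope of the results.

\begin{example}
In \cite[Example 1.3]{NT} one has $n=5$, $m=3$, and $B$ is a point. Products with Euclidean spaces and shrinking flat tori show that the bound $\min\{n-5,m-3\}$ is attained whenever $3\leq m\leq n-2$.
\end{example}

\begin{example}\label{ex_sten}
The Hopf circle acts freely and isometrically on $T^*S^3$ with Stenzel's Ricci flat metric \cite{St}. Divide by cyclic subgroups of growing order and scale down. The local covers do not collapse, and the limit is the cone over $(S^2\times S^3)/S^1$, a four manifold with $b_2=2$. The vertex is not even a topological orbifold point, although $m=n-1$. This cannot happen with bounded sectional curvature \cite[Corollary 2.1]{NT}.
\end{example}

\begin{example}
Without a hypothesis on the covers one can have $B=X$. We use the Gibbons-Hawking ansatz, in the spirit of \cite{Ha}. Let $q_1,q_2,\dots$ be distinct points which are dense in $\R^3$. Put $V_N=1+\sum_{j\leq N}\mu_j/|x-q_j|$ with $\mu_j>0$, and let $d_N$ be the length metric of $V_N\,dx^2$. The tangent cone of $d_N$ at $q_j$, $j\leq N$, is the cone over a sphere of radius $1/2$, which is not flat.

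Replace the $j$th pole by $\lfloor2\mu_j/\tau\rfloor$ distinct poles of weight $\tau/2$ that tend to $q_j$ as $\tau\to0$. The resulting multi-Taub-NUT metrics are complete and Ricci flat, with circle fibers of length at most $2\pi\tau$. Averaging over broken segments shows that the base distances are at most $C|x-x'|^{1/2}$ for $|x-x'|\leq1$, uniformly in $\tau$. Since the potentials converge away from the $q_j$, these manifolds converge to $(\R^3,d_N)$.

As $\mu_N\to0$ we have $d_N\to d_{N-1}$ locally uniformly, and $V_N/V_{N-1}\to1$ uniformly near $q_1,\dots,q_{N-1}$. So the $\mu_N$ can be chosen successively with
\[
0\leq d_N(x,x')-d_{N-1}(x,x')\leq2^{-N}\big(d_j(x,q_j)+d_j(x',q_j)\big)
\]
for $j<N$ and $|x|,|x'|\leq N$. Then $d=\lim d_N$ is again a limit of Ricci flat four manifolds, and it has the same nonflat tangent cone at each $q_j$. As $B$ is closed, $B=X$.
\end{example}

\section{Local Structure of the Limit}\label{sec_loc}

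The purpose of this section is to record the local model for $X$, which is standard. After multiplying by shrinking flat tori we may assume $n\geq4$, and we put $k=n-4$.

A \emph{noncollapsed space} is a connected, locally compact length space $Y$ in which each point has a ball that is a limit of relatively compact balls in $n$-manifolds with $|\Ric|\leq n-1$ and volume bounded below. We only use balls which, before rescaling, are small enough to be such limits. A \emph{blowup} is a pointed limit of $(r_i^{-1}Y,z_i)$ with $r_i\to0$ and $z_i$ in a compact set. It is again a noncollapsed space, and its regular part is Ricci flat.

For a finite group $\Gamma\leq SO(4)$ acting freely on $S^3$, let $C_\Gamma=\R^k\times\R^4/\Gamma$, with coordinates $(t,x)$. We call $L=\R^k\times\{0\}$ its \emph{spine}. We use the following results.

\begin{enumerate}
\item[(N1)] \cite{CC1} The ratio $\cH^n(B_r(y))/V_{-1}(r)$ is nonincreasing in $r$ and continuous under convergence. Its limit $\theta(y)$ as $r\to0$ is lower semicontinuous. In a blowup, a point about which the Euclidean volume ratio is constant is a cone vertex, and the vertices of a cone form a Euclidean factor. The points at which no tangent cone splits off $\R^{j+1}$ form a set of Hausdorff dimension at most $j$.
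\item[(N2)] \cite{An}, \cite{CC1} The regular set $\mathcal R=\{\theta=1\}$ is an open manifold. In harmonic coordinates its metric is in $W^{2,p}$ for all $p<\infty$ and satisfies the Ricci bound. Convergence is $C^{1,\alpha}$ on compact subsets of the regular set of the limit. In particular, limits of singular points are singular.
\item[(N3)] \cite{CN} The singular set $S=Y\setminus\mathcal R$ has $\dH S\leq k$. A noncollapsed Ricci flat cone which splits off $\R^k$ is some $C_\Gamma$.
\item[(N4)] \cite{JN} The set $S$ is countably $k$-rectifiable, and at $\cH^k$-almost every point of $S$ the tangent cone is unique and equal to some $C_\Gamma$.
\item[(N5)] \cite[Theorem 3.9]{CC2} A closed set of $\cH^{n-1}$ measure zero does not disconnect $Y$.
\end{enumerate}

Isometries of $C^{1,\alpha}$ metrics are $C^{2,\alpha}$ \cite{Ta}, and convergent sequences of isometries converge in $C^1$ on the regular set. Since $\mathcal R$ is connected, an isometry which is trivial on an open set is trivial. By the Bochner-Montgomery theorem \cite{MZ}, a group acting effectively, properly and isometrically on $Y$ is a Lie group.

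\begin{theorem}\label{thm_loc}
Under the hypotheses of Theorem \ref{thm_top}, let $x\in X$. There are a noncollapsed space $Y$ and an effective, proper, isometric action of a Lie group $G$ on $Y$ with the following properties.
\begin{enumerate}
\item A ball about $x$ is identified with $Y/G$ by a local isometry, and $\theta\geq v$ over $x$.
\item The identity component $G_0$ is nilpotent.
\item If $G_0$ fixes $z\in Y$, then near $z$ its action is the limit of free isometric actions of finite groups $K_i$ on the approximating manifolds.
\end{enumerate}
\end{theorem}

\begin{proof}
By the generalized Margulis lemma \cite[Theorem 1]{KW}, there is $0<\epsilon<\rho/10$ such that the image $\Lambda_i$ of $\pi_1(B_\epsilon(x_i))$ in $\pi_1(B_\rho(x_i))$ has a nilpotent subgroup of index at most $C(n)$ and class at most $n$. Let $W_i=\Lambda_i\cdot B_\epsilon(\tilde x_i)$, with its length metric. For $s<\epsilon$, each point of $W_i$ is within $s$ of the center of an $s$-ball of the cover that lies in $W_i$. By volume comparison these balls have volume at least $cs^n$, while the $\epsilon$-balls of $W_i$ have bounded volume. So the $W_i$ are precompact, and a subsequence of $(W_i,\tilde x_i,\Lambda_i)$ converges equivariantly to some $(\bar Y,y,G')$.

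Let $Y$ be the component of $G'\cdot B_{\epsilon/3}(y)$ containing $y$. Let $G$ be the group of isometries of $Y$ induced by the elements of $G'$ which preserve it. Then (1) holds. The group $G'$ has a closed nilpotent subgroup of finite index, which gives (2).

If $G_0$ fixes $z$, the orbit of $z$ is discrete. Choose $z_i\to z$ and a small $\sigma>0$. The elements of $\Lambda_i$ that move $z_i$ by less than $\sigma$ then move it by $o(1)$. So they form a finite group, and near $z$ these groups converge to the isotropy group $G_z$. Since $G_0$ is open in $G_z$, the elements that are close to $G_0$ form subgroups $K_i$ converging to $G_0$. They act freely because they consist of deck transformations.
\end{proof}

We write $\pi:Y\to X$ for the projection. Every compact connected subgroup of $G_0$ lies in one central torus. Hence the identity component $T_y$ of an isotropy group $G_y$ is a central torus of $G_0$, and only countably many such tori occur.

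\section{Removable Singularities}\label{sec_rem}

In this section we prove the following criterion for an orbifold point.

\begin{theorem}\label{thm_rem}
For each $\Gamma\neq1$ there is $\epsilon>0$ with the following property. Let $Y$ be a noncollapsed space with $|\Ric|\leq\epsilon$, and let $y\in S$. Suppose that for all $z\in S\cap B_{100}(y)$ and $r\leq1$ the ball $B_{100r}(z)$, rescaled by $1/r$, has an $\epsilon$-Gromov-Hausdorff approximation to $B_{100}(0)\subseteq C_\Gamma$ which takes $z$ to $0$ and $S$ to an $\epsilon$-dense subset of the spine. Then $y$ is an orbifold point.
\end{theorem}

For Einstein five manifolds, curves of singular points are removed in \cite{HO}. Antonelli and Sz\'ekelyhidi \cite{AS} construct a $C^{1,\alpha}$ structure on the regular set of a noncollapsed RCD space which has bounded Ricci curvature outside a set of codimension greater than two. Theorem \ref{thm_rem} is a statement of the same kind for a branched cover, and we give a direct proof.

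Below, $\Psi$ denotes a quantity that tends to zero with $\epsilon$, and $d_S=d(\cdot,S)$. By (N2) we may assume that, outside a $\Psi$-neighborhood of the spine, each approximation is an embedding under which the rescaled metric is $\Psi$-close to the flat one in $C^{1,\alpha}$. We call it the \emph{chart at $(z,r)$}. Overlapping charts at comparable scales differ by maps that are $C^2$-close to homotheties of $C_\Gamma$. Patching the functions $|x|$ with a partition of unity, we get a $C^2$ function $b$ on $B_{60}(y)\setminus S$ with
\[
|b/d_S-1|+\big||\nabla b|-1\big|\leq\Psi .
\]
Thus a point with $b<s\leq1$ flows along $\nabla b$ to $\{b=s\}$ by a path of length at most $2s$.

\begin{lemma}\label{lem_cover}
There is a space $\hat Y$ with an isometric $\Gamma$ action and $\hat Y/\Gamma=B_{30}(y)$, such that $S$ lifts bijectively and the action is free elsewhere. For $z\in S\cap B_{10}(y)$ and $r\leq1$, the chart at $(z,r)$ lifts to a $\Psi$-approximation $\phi_{z,r}$ from the rescaled ball $\hat B_{10r}(z)\subseteq\hat Y$ to $B_{10}(0)\subseteq\R^n$.
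\end{lemma}

\begin{proof}
Flowing up to $\{b=1\}$ maps $B_{50}(y)\setminus S$ continuously into the domain of the chart at $(y,1)$. Pull back the covering $\R^n\setminus L\to C_\Gamma\setminus L$ by this map.

For $z\in S\cap B_{30}(y)$, let $\Sigma(z,r)$ correspond to $\{t=0,|x|=1\}$ under the chart at $(z,r)$. Our covering is connected over $\Sigma(z,r)$ when $1/2\leq r\leq1$. In the chart at $(z,r)$, the submanifold $\Sigma(z,r/2)$ is $C^1$-close to $\{t=0,|x|=1/2\}$. So it is isotopic to $\Sigma(z,r)$ in the complement of $S$, and by induction the covering is connected over every $\Sigma(z,r)$. Having degree $|\Gamma|$, it is the universal covering over each chart, restricted to $B_{20r}(z)$. In particular the fiber over $p$ has diameter at most $Cd_S(p)$. Completing the cover therefore adds one point over each point of $S\cap B_{30}(y)$, and this defines $\hat Y$.

To compare distances fix a small $s$. A path in $\{b\geq sr\}$ has nearly its Euclidean length. For any other path, consider the part between its first and last visits to $\{b\leq sr\}$. Its length is at least the distance in $Y$ between its ends, which is their Euclidean distance up to $(Cs+\Psi)r$. Conversely, a Euclidean segment can be pushed into $\{b\geq sr\}$ at a cost $Csr$. Letting $s\to0$ slowly with $\epsilon$ finishes the proof.
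\end{proof}

The main estimate is a maximum principle. It rests on the strict superharmonicity of $|x|^{-a}$ on $\R^4\setminus\{0\}$ for $0<a<2$. Fix $a=1/n$, and write $U_s(p)$ for the ball in $\hat Y$ of radius $s\,d_S(p)$ about $p$.

\begin{lemma}\label{lem_max}
There are $c,C>0$ such that the following holds for small $\epsilon$. Let $z\in S\cap B_8(y)$ and $r\leq1$. Let $f\geq0$ be continuous on $\hat B_r(z)\setminus S$, with $d_Sf\leq A$ and
\begin{equation}\label{eq_mean}
f(p)\leq\avg_{U_{1/4}(p)}f+c\sup_{U_{1/2}(p)}f+A/r
\end{equation}
whenever $U_1(p)\subseteq\hat B_r(z)$. Then $f\leq CA\,r^{a-1}d_S^{-a}$ on $\hat B_{r/2}(z)\setminus S$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and put $D=1-d(z,\cdot)$. For $\sigma>0$ let
\[
w=\sigma d_S^{-1}+D^{a-1}d_S^{-a}\geq1,\qquad M=\sup f/w<\infty .
\]
By superharmonicity in the model there are $\beta,\lambda>0$, depending only on $n$, such that wherever $d_S(p)<\lambda D(p)$,
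\[
\avg_{U_{1/4}(p)}w\leq(1-\beta)w(p),\qquad\sup_{U_{1/2}(p)}w\leq3w(p).
\]
Take $c=\beta/6$. At these points \eqref{eq_mean} gives $f/w\leq(1-\beta/2)M+A$. At the remaining points $f\leq A/d_S\leq A\lambda^{a-1}w$. Hence $M\leq CA$, and we let $\sigma\to0$.
\end{proof}

Let $h$ be harmonic on $\hat B_r(z)\setminus S$ with $|h|\leq A$. Interior estimates give $d_S|\nabla h|\leq CA$ on $\hat B_{r/2}(z)$. The balls $U_{1/2}(p)$ are almost Euclidean, so by compactness $|\nabla h|$ satisfies \eqref{eq_mean}. The lemma gives $|\nabla h|\leq CAr^{a-1}d_S^{-a}$ on $\hat B_{r/4}(z)$, and this is integrable along the flow lines of $\nabla b$. Bounded harmonic functions on $\R^n$ extend across $L$. By compactness again we conclude:
\begin{equation}\label{eq_approx}
|h-h_0\circ\phi_{z,r}|\leq\Psi A\ \text{ on }\hat B_{r/8}(z)\setminus S,\ \text{ for some Euclidean harmonic }h_0 .
\end{equation}

The next lemma uses the transformation technique of \cite{CN}, \cite{CJN}.

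\begin{lemma}\label{lem_trans}
There is $\tau=\tau(n)>0$ such that, given a small $\eta>0$, the following holds for small $\epsilon$. There is a harmonic map $u:\hat B_8(y)\setminus S\to\R^n$ with $|u-\phi_{y,1}|\leq\Psi$ on $\hat B_5(y)$. For each $z\in S\cap B_2(y)$ and $r=\tau^i$, $i\geq0$, there is an affine automorphism $P$ of $\R^n$ with $|Pu-\phi_{z,r}|\leq\eta$ on $\hat B_r(z)$.
\end{lemma}

\begin{proof}
Take $\phi=\phi_{y,1}$ to be continuous. Solving Dirichlet problems with data $\phi$ on an exhaustion of $\{|\phi|<9\}\setminus S$ produces a bounded harmonic map $u$. As $\epsilon\to0$, any limit of $u$ is bounded and harmonic on $B_9(0)\setminus L$. By local barriers it equals the identity on $\partial B_9(0)\setminus L$, so it is the identity. Together with \eqref{eq_approx} this gives the first claim and the case $i=0$.

Suppose that $P$ exists at scale $r$. Apply \eqref{eq_approx} to $Pu$. We obtain a Euclidean harmonic map $h_0$ with $|h_0-\mathrm{id}|\leq2\eta$ on $B_{1/9}(0)$. Thus $|dh_0(0)-I|\leq C\eta$, and $h_0$ differs from its affine part by at most $C\eta\tau^2$ on $B_{2\tau}(0)$. So on $\hat B_{\tau r}(z)$,
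\[
\big|\tau^{-1}dh_0(0)^{-1}(Pu-h_0(0))-\tau^{-1}\phi_{z,r}\big|\leq C\eta\tau+\Psi/\tau .
\]
Up to an orthogonal map, $\tau^{-1}\phi_{z,r}$ is $\Psi$-close to $\phi_{z,\tau r}$. Choosing $\tau$ with $C\tau\leq1/2$, and then $\epsilon$ small, completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rem}]
We show that $u$ extends to a chart in which the metric is $W^{2,p}$. The constant $\eta$ is small, and $\epsilon$ is much smaller.

Let $p\in\hat B_{1/4}(y)\setminus S$, and let $z$ be a nearest point of $S$. Apply Lemma \ref{lem_trans} with $\tau r<4d_S(p)\leq r$. By interior estimates, $Pu$ is $C\eta$-close to $\phi_{z,r}$ in the rescaled $C^2$ norm on $U_{1/2}(p)$. So $u$ is a harmonic chart there, and
\[
f=|(du)^{-1}\nabla^2u|\quad\text{satisfies}\quad d_Sf\leq C\eta .
\]
Here $f$ is the norm of the Christoffel symbols of $u$. It is unchanged by affine transformations of $u$.

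We check \eqref{eq_mean}. Rescale so that $d_S(p)=1$, and normalize $u$ so that $du(p)$ is an isometry. Let $M\leq C\eta$ be the supremum of $f$ on $U_{1/2}(p)$, and let $\epsilon'$ be the rescaled Ricci bound. Then $g_{ij}-\delta_{ij}$ and $\partial g$ are $O(M)$, and
\begin{equation}\label{eq_ric}
g^{rs}\partial_r\partial_sg_{ij}=-2\Ric_{ij}+O(|\partial g|^2).
\end{equation}
By the $W^{2,p}$ estimates, $g_{ij}$ differs from a Euclidean harmonic function by $O(M^2+\epsilon')$ in $C^1(U_{1/3}(p))$. The Christoffel symbols are therefore harmonic up to $O(M^2+\epsilon')$ in $C^0$. The mean value inequality gives, in the original scale,
\[
f(p)\leq\avg_{U_{1/4}(p)}f+C\eta\sup_{U_{1/2}(p)}f+C\epsilon\,d_S(p).
\]
By Lemma \ref{lem_max}, $f\leq C\eta\,d_S^{-a}$ on $\hat B_{1/8}(y)$.

Where $b\geq1/100$, the differential $du$ is $\Psi$-close to an isometry. Integrating the bound on $f$ along $\nabla b$ shows that $du$ is $C\eta$-close to an isometry on all of $\hat B_{1/16}(y)\setminus S$. So for $z$ near $y$ and $r$ small, the linear part of the map $P$ in Lemma \ref{lem_trans} is $r^{-1}$ times an almost orthogonal map. It follows that $u$ extends to a bi-Lipschitz map near $y$. Indeed, two points $p,p'$ either both lie in $U_{1/2}(p)$, or both lie in a ball $\hat B_r(z)$ with $r=\tau^i\leq Cd(p,p')$.

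By hypothesis, there is a small fixed $\lambda$ such that the part of $S$ in an $r$-ball is covered by $\lambda^{-k-1}$ balls of radius $\lambda r$. Iterating, the $s$-neighborhood of $u(S)$ has volume at most $Cs^3$. In particular $u(S)$ does not separate a small ball $D$ about $u(y)$. The image of the complement of $S$ is open and closed in $D\setminus u(S)$, so the image of $u$ contains $D$.

On $D\setminus u(S)$ the metric is close to $\delta_{ij}$, and $|\partial g|\leq Cd_S^{-a}$. Hence $\partial g\in L^q$ for $q=5n/2$. Cutting off at distance $s$ from $u(S)$ makes errors of size $O(s^{2-a})$. Therefore $g\in W^{1,q}(D)$, and \eqref{eq_ric}, written in divergence form, holds weakly on $D$. Its coefficients are H\"older continuous and its right side lies in $L^{q/2}$, with $q/2>n$. So $g\in C^1$. The right side is then bounded, and $g\in W^{2,p}$ for all $p<\infty$. If derivatives of $\Ric$ are bounded, the usual bootstrap continues.

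The length metric of $g$ is the metric of $\hat Y$ near $y$, since curves can be moved off $u(S)$. The group $\Gamma$ acts by isometries fixing $y$, so $y$ is an orbifold point of $Y$.
\end{proof}

\section{The Codimension Four Stratum}\label{sec_four}

Our goal here is the noncollapsed case of Theorem \ref{thm_top}.

\begin{theorem}\label{thm_four}
The set $B_Y$ of nonorbifold points of a noncollapsed space $Y$ satisfies $\dT B_Y\leq n-5$.
\end{theorem}

Closeness to $C_\Gamma$ at one scale is not known to persist at smaller scales. We show that it does persist together with a topological condition.

Say that $(z,r)$ is \emph{$\epsilon$-flat} if the ball $B_{r/\epsilon}(z)$, rescaled by $1/r$, is $\epsilon$-close to $B_{1/\epsilon}(0)\subseteq C_\Gamma$, with $z$ corresponding to $0$. The spine coordinate can then be approximated by a continuous map $t:B_{10r}(z)\to\R^k$, which is unique up to $O(k)$ and an error $\Psi$. By (N2), $S\cap B_{10r}(z)$ lies within $\Psi r$ of the spine.

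\begin{definition}
Let $Z\subseteq S$ be compact and $z\in Z$. An $\epsilon$-flat pair $(z,r)$ is \emph{essential} if the restriction of $t$ to $Z\cap\{d(z,\cdot)=r\}$ has no continuous extension $Z\cap\{d(z,\cdot)\leq r\}\to\R^k\setminus\{0\}$.
\end{definition}

By Borsuk's homotopy extension theorem \cite{HW}, the existence of such an extension depends only on the homotopy class in $\R^k\setminus\{0\}$. If $(z,r)$ is essential and $|w|\leq1/2$, then $t-w$ must therefore vanish somewhere on $Z\cap\{d(z,\cdot)\leq r\}$. So $Z$ is $\Psi$-dense in the ball of radius $1/2$ of the spine. For $k=0$ every $\epsilon$-flat pair is essential.

\begin{prop}\label{prop_ess}
For each $\Gamma\neq1$ there is $\delta>0$ with the following property. Let $Z\subseteq S$ be a compact set on which $\theta$ varies by at most $\delta$. Suppose that $y\in Z$, that $(r_i^{-1}Y,y)\to C_\Gamma$ with $r_i\to0$, and that the pairs $(y,r_i)$ are essential. Then $y$ is an orbifold point.
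\end{prop}

\begin{proof}
Fix a small $\epsilon$. By (N1) there is $R>0$ such that the volume ratio of $B_s(z)$ is within $2\delta$ of $1/|\Gamma|$ for all $s\leq R$ and all $z\in Z$ near $y$. We claim the following for small $\delta$, for $r\ll R$, and for $z\in Z$ near $y$:
\begin{quote}
If $(z,r)$ is $\epsilon$-flat and essential, then so is $(z',r/2)$ for every $z'\in Z\cap B_{r/4}(z)$.
\end{quote}

Suppose that flatness fails along a sequence with $\delta\to0$ and $r/R\to0$, and pass to the rescaled limit. Every limit point of $Z$ has constant volume ratio $1/|\Gamma|$, so it is a cone vertex. By the density of $Z$ in the spine, there are $k+1$ vertices whose mutual distances are $\Psi$-close to those of a fixed $k$-simplex. So the limit splits off $\R^k$. By (N3) it is $C_{\Gamma'}$ with $|\Gamma'|=|\Gamma|$. There are finitely many such cones, so for small $\epsilon$ it is $C_\Gamma$. This is a contradiction.

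Now let $t'$ be the spine coordinate of $(z',r/2)$. Up to $O(k)$ and an error $\Psi$ it equals $2(t-t(z'))$. It has no zero on the part of $Z$ in $\{d(z,\cdot)\leq r\}\setminus B_{r/2}(z')$, and on $Z\cap\{d(z,\cdot)=r\}$ it is homotopic to $t$. If $(z',r/2)$ were not essential, we could change $t'$ inside $B_{r/2}(z')$ so that it had no zero on $Z$. Then $(z,r)$ would not be essential. This proves the claim.

Start from $(y,r_i)$ with $i$ large. By induction, $(z,2^{-j}r_i)$ is $\epsilon$-flat and essential for all $j\geq1$ and $z\in Z\cap B_{r_i/4}(y)$. At each of these scales $S$ is close to the spine and $Z$ is dense in it. Applying this at a scale comparable to the distance from a point of $S$ to $Z$ shows that $S=Z$ near $y$. After rescaling, the hypotheses of Theorem \ref{thm_rem} hold with $\Psi$ in place of $\epsilon$.
\end{proof}

It remains to find an essential point.

\begin{lemma}\label{lem_stable}
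If $Z\subseteq S$ is compact and $\dT Z\geq k$, then there are $y\in Z$ and $r_i\to0$ such that $(r_i^{-1}Y,y)$ converges to some $C_\Gamma$ and the pairs $(y,r_i)$ are essential.
\end{lemma}

\begin{proof}
For $k=0$ take any $y\in Z$ and use (N3). Let $k\geq1$. By \cite[Theorem VI.2]{HW} some continuous map $Z\to\R^k$ has a stable value, that is, a value taken by all uniformly nearby maps. Approximating it, we get a Lipschitz map $f:Y\to\R^k$ whose restriction to $Z$ has an open set of stable values.

By (N4) and the area formula, there are countably many compact sets $E\subseteq Z$ on which $f$ is bi-Lipschitz, such that the rest of $Z$ has image of measure zero. So we can choose a stable value $w$ with the following property. Each $z\in Z\cap f^{-1}(w)$ has a unique tangent cone $C_\Gamma$, and lies in some $E$ for which $w$ is a density point of $f(E)$.

Fix such a $z$ and any sequence $r_i\to0$. Along a subsequence, $(f-w)/r_i$ converges to a Lipschitz map $F:C_\Gamma\to\R^k$. The rescaled inverses of $f|_E$ converge to a bi-Lipschitz map $\Phi:\R^k\to L$ with $F\circ\Phi=\mathrm{id}$. By invariance of domain $\Phi$ is onto, so $F|_L$ is a homeomorphism fixing $0$. Since $Z$ accumulates only on $L$, the point $z$ is isolated in $Z\cap f^{-1}(w)$. This fiber is therefore finite.

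Suppose that every $z$ in the fiber has arbitrarily small radii $r$ for which the restriction of $f$ to $Z\cap\{d(z,\cdot)=r\}$ extends over $Z\cap\{d(z,\cdot)\leq r\}$ omitting $w$. After a radial retraction, the extension takes values within $r\operatorname{Lip}f$ of $w$. Doing this in disjoint balls gives arbitrarily small perturbations of $f|_Z$ that omit $w$, contrary to stability. So there is a point $y$ of the fiber for which no such extension exists at any small radius.

Choose $r_i$ and $F$ at $y$ as above. On $Z\cap\{d(y,\cdot)=r_i\}$ the map $(f-w)/r_i$ is homotopic to $F|_L\circ t$ in $\R^k\setminus\{0\}$ for large $i$. An extension of $t$ without zeros would give one of $F|_L\circ t$, and hence one of $f-w$. So $(y,r_i)$ is essential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_four}]
On a compact subset of $Y$ the density $\theta$ is bounded below, so only finitely many cones $C_\Gamma$ occur. Let $\delta$ be the least of the corresponding constants in Proposition \ref{prop_ess}. By semicontinuity the sets $\{s<\theta\leq s+\delta\}$ are locally closed. So the part of $B_Y$ in our compact set is a countable union of compact sets $Z\subseteq S$ on which $\theta$ varies by at most $\delta$. If one of them had $\dT Z\geq k$, it would contain an orbifold point by Lemma \ref{lem_stable} and Proposition \ref{prop_ess}. The countable sum theorem \cite[Theorem III.2]{HW} now gives $\dT B_Y\leq k-1$.
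\end{proof}

\section{Fixed Points of Toric Actions}\label{sec_tori}

Let $Y$ and $G$ be as in Theorem \ref{thm_loc}. This section is devoted to the following estimates.

\begin{theorem}\label{thm_fix}
Let $H\leq G_0$ be a torus of dimension $j$.
\begin{enumerate}
\item $\dH\Fix(H)\leq n-j-2$ if $j\geq2$, and $\dH\Fix(H)\leq n-j-3$ if $j\geq3$.
\item If $j=2$, then $\dH\big(\Fix(H)\setminus\pi^{-1}(\partial X)\big)\leq n-5$.
\item If $\dim G\geq1$, then $\dH\Fix(G_0)\leq n-5$.
\end{enumerate}
\end{theorem}

Part (3) replaces the isotropy estimate of \cite[Theorem 2.1]{NT}, which says that $\Fix(G_0)$ is empty and which fails in Example \ref{ex_sten}. We start with an equivariant form of Federer's dimension reduction.

\begin{lemma}\label{lem_red}
Let a $j$-torus $H$ act effectively and isometrically on a noncollapsed space $Y$. Let $\ell\geq0$ be an integer, and let $A\subseteq\Fix(H)$ be nonempty and relatively open with $\dH A>\ell-1$. Then there are points $z_i$ converging in $A$ and $r_i\to0$ with
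\[
(r_i^{-1}Y,z_i,H)\to(\R^\ell\times C(\Sigma),0,H_\infty).
\]
The group $H_\infty$ fixes the factor $\R^\ell$ through the vertex pointwise, and it contains a $j$-torus.
\end{lemma}

\begin{proof}
For $\ell=0$ take any tangent cone. Otherwise choose $s>\ell-1$ and a compact subset of $A$ of positive $\cH^s$ measure. Blow up at a point where its Hausdorff content has positive upper density. The limit of this set is fixed by the limit group and has positive $\cH^s$ measure. Suppose that we have reached a cone with a fixed factor $\R^{\ell'}$, where $\ell'<\ell$. Since $\ell'<s$, there is a density point off this factor. The ray through it is fixed as well, so blowing up there gives a fixed factor $\R^{\ell'+1}$. A diagonal argument yields the required sequence.

The limit $H_\infty$ is a compact abelian Lie group. Let $q$ be a prime. After passing to a subsequence, the $q$-torsion subgroup $(\mathbb Z/q)^j$ of $H$ maps homomorphically to $H_\infty$. If $\gamma$ is in the kernel, averaging a chart near a regular point over the powers of $\gamma$ gives a $\gamma$-invariant chart for large $i$. Hence $\gamma=1$. As this holds for all $q$, we get $\dim H_\infty\geq j$.
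\end{proof}

When $\ell=k$ the limit is a cone $C_\Gamma$, possibly with $\Gamma=1$, and $H_\infty$ preserves $t$ and $|x|$. Suppose more generally that $(N_i,z_i,K_i)$ converges to this limit, where the $K_i$ are compact groups. Averaging approximations of $(t,|x|)$ over $K_i$ gives invariant maps
\begin{equation}\label{eq_inv}
(t_i,b_i)\to(t,|x|).
\end{equation}
The convergence is uniform on $B_5(z_i)$ and $C^1$ away from the spine, and the maps can be taken smooth if $N_i$ is a manifold. Their fibers over points near $(0,1)$ are diffeomorphic to $S^3/\Gamma$.

We also use an elementary fact about a $j$-torus $H$ acting effectively on a closed connected $(j+1)$-manifold. The orbit space is a circle or an interval. In the second case the manifold fibers over the torus $H/(H_-H_+)$, where $H_\pm$ are the isotropy groups at the ends. Thus
\begin{equation}\label{eq_coh}
\dim H_-+\dim H_+\geq j\quad\text{if the fundamental group is finite.}
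\end{equation}

The last ingredient is a bordism obstruction.

\begin{lemma}\label{lem_bord}
Let $F$ be a compact, connected, orientable four manifold with boundary $\Sigma=S^3/\Gamma$. If a finite group $K$ acts freely on $F$, then $|K|$ divides $|\Gamma|$.
\end{lemma}

\begin{proof}
By the Lefschetz theorem $K$ preserves the orientation of $\Sigma$, hence that of $F$. Since $\Sigma/K$ bounds $F/K$, its fundamental class maps to zero in $H_3(BK;\mathbb Z)$. Consider the homology spectral sequence of $\Sigma\to\Sigma/K\to BK$. The kernel of $H_3(\Sigma/K)\to H_3(BK)$, modulo the image of $H_3(\Sigma)$, is built from subquotients of $H_2(K;H_1(\Sigma))$ and $H_1(K;H_2(\Sigma))$. The first group is killed by $|\Gamma|$ and the second is zero. So $|\Gamma|[\Sigma/K]$ lies in the image of $H_3(\Sigma)$, which is generated by $|K|[\Sigma/K]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fix}]
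(1) We prove this for any effective isometric torus action on a noncollapsed space. If the first bound fails, Lemma \ref{lem_red} gives an effective action of a $j$-torus on a link $\Sigma$ with $\dim\Sigma\leq j$. The regular part of $\Sigma$ contains a free orbit, which must be open and closed. So $\Sigma$ is a flat $j$-torus. But $\Ric_\Sigma=j-1>0$, a contradiction.

If the second bound fails, we get an effective action of a $j$-torus on $\Sigma$ with $\ell=n-j-2$ and $\dim\Sigma=j+1$. Suppose that a point of $\Sigma$ has isotropy of dimension $i\geq2$. Its isotropy torus then fixes a subset of $\R^\ell\times C(\Sigma)$ of dimension $\ell+1+j-i=n-i-1$, contrary to the first bound. So every orbit in $\Sigma$ has codimension at most two. The singular set is invariant and has codimension at least four, so $\Sigma$ is a closed manifold with positive Ricci curvature. Myers' theorem and \eqref{eq_coh} give $j\leq2$, again a contradiction.

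(2) Otherwise apply Lemma \ref{lem_red} with $\ell=k$ and $A=\Fix(H)\setminus\pi^{-1}(\partial X)$. For large $i$, choose a fiber $S^3/\Gamma$ of \eqref{eq_inv} that contains a free $H$-orbit. By \eqref{eq_coh}, some circle in $H$ fixes a point of this fiber. The circle acts trivially on the normal space of the fiber. So near this regular point its fixed set has codimension two. By (1), a generic point of that fixed set has one dimensional isotropy in $G$. By Proposition \ref{prop_quot} it projects to $\partial X$. Letting $i\to\infty$, we find that $\lim z_i\in A$ projects to the closed set $\partial X$. This is a contradiction.

(3) If $G_0$ has a fixed point it is a torus. Suppose that the bound fails, and apply Lemma \ref{lem_red} with $\ell=k$. By Theorem \ref{thm_loc}(3) and a diagonal argument, there are smooth manifolds $N_i$ with $|\Ric|\to0$ and free isometric actions of finite groups $K_i$ such that
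\[
(N_i,z_i,K_i)\to(C_\Gamma,0,H_\infty).
\]
Since $G_0$ is infinite, we may arrange that $|K_i|\to\infty$.

We claim that $B_3(z_i)$ is orientable for large $i$. If not, the two lifts of $z_i$ to the orientation cover of $B_{100}(z_i)$ are at distance at most $6$. A subsequence of the preimages of $B_{10}(z_i)$ then converges to a connected noncollapsed space. Over $B_{10}(0)\setminus L$ this limit is the orientation cover, which is disconnected because $\Gamma\leq SO(4)$. The preimage of $L$ has codimension four, so this contradicts (N5).

Choose a regular value $w$ of $t_i$ near $0$. Then $\{t_i=w,\ b_i\leq1\}$ is a compact $K_i$-invariant four manifold with boundary $S^3/\Gamma$. It lies in $B_3(z_i)$ and has trivial normal bundle, so it is orientable. Lemma \ref{lem_bord}, applied to the component containing the boundary, gives $|K_i|\leq|\Gamma|$. This is a contradiction.
\end{proof}

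\section{Proof of Theorems \ref{thm_top} and \ref{thm_haus}}\label{sec_main}

Both statements are local, so we work in a model $\pi:Y\to Y/G$ and write $B$ for the nonorbifold points of $Y/G$. For now put $m=n-\dim G$. Let
\[
Y_j=\{y\in Y:\dim G_y=j\},\qquad e_j=n-m-j .
\]
The set $Y_j$ is invariant and locally closed, and its orbits have dimension $e_j$. It lies in the union of the fixed sets of countably many $j$-tori.

\begin{lemma}\label{lem_desc}
If $A\subseteq Y_j$ is invariant, then $\dH\pi(A)\leq\dH A-e_j$. If $A$ is also locally closed, then $\dT\pi(A)\leq\dT A-e_j$.
\end{lemma}

\begin{proof}
Every orbit in $A$ contains a topological $e_j$-cell, so it has positive $\cH^{e_j}$ measure. The first claim follows from Eilenberg's inequality \cite[2.10.25]{Fe}.

By the slice theorem \cite{Pa}, near a point $y$ the set $A$ is homeomorphic to $\R^{e_j}\times\Sigma$, and $\pi(A)$ to $\Sigma/G_y$, for a locally compact slice $\Sigma$. All points of $\Sigma$ have isotropy of dimension $j$, so $G_y$ acts on $\Sigma$ through a finite group. Open finite-to-one maps preserve dimension, and a product with an interval raises the dimension of a compact metric space by one \cite{En}. This gives the second claim.
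\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_top} and \ref{thm_haus}]
Let $E_j$ be the set of orbifold points $y$ of $Y$ in $Y_j$ at which $\Fix(T_y)$ has codimension greater than $2j$. It is empty for $j=0$. By Proposition \ref{prop_quot},
\[
B\subseteq\bigcup_j\pi(B_Y\cap Y_j)\cup\bigcup_{j\geq1}\pi(E_j),\qquad\dH E_j\leq n-2j-2 .
\]
All these sets are $\sigma$-compact and $\dT\leq\dH$, so we may estimate them one at a time for either dimension.

We first prove the bounds in terms of $m$. Lemma \ref{lem_desc}, together with (N3) and Theorems \ref{thm_four} and \ref{thm_fix}, gives
\begin{align*}
\dH\pi(E_j)&\leq m-j-2&&(j\geq1),\\
\dH\pi(Y_j)&\leq m-3&&(j\geq3),\\
\dT\pi(B_Y\cap Y_j)&\leq m+j-5&&(j\leq2),\\
\dH\pi(B_Y\cap Y_j)&\leq m+j-4&&(j\leq2),\\
\dH\big(\pi(Y_2)\setminus\partial X\big)&\leq m-3 .
\end{align*}
Hence
\[
\dT B\leq m-3,\qquad\dH(B\setminus\partial X)\leq m-3,\qquad\dH B\leq m-2 .
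\]
The complement of these sets is an open dense orbifold of dimension $m$. So $m$ is the same in all local models, and it equals $\dH X$.

We now prove the bounds in terms of $n$. If $j<\dim G$ then $e_j\geq1$. Since $B_Y$ and $E_j$ have Hausdorff dimension at most $n-4$, the sets $\pi(B_Y\cap Y_j)$ and $\pi(E_j)$ have Hausdorff dimension at most $n-5$. If $j=\dim G\geq1$ then $Y_j=\Fix(G_0)$, which has Hausdorff dimension at most $n-5$ by Theorem \ref{thm_fix}(3). So $\dH B\leq n-5$ when $m<n$. When $m=n$ we have $B\subseteq\pi(B_Y)$, and $\dT B\leq n-5$ by Theorem \ref{thm_four}. This proves Theorem \ref{thm_top} and Theorem \ref{thm_haus}(1).

Finally suppose that $v>1/2$. Then $\theta>1/2$ over a neighborhood of $x$, so no tangent cone there is $C_\Gamma$ with $\Gamma\neq1$. By (N1) and (N3), $\dH B_Y\leq n-5$ over this neighborhood. Using this in place of Theorem \ref{thm_four} turns each topological bound above into a Hausdorff bound. This proves Theorem \ref{thm_haus}(2).
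\end{proof}

\appendix
\section{Quotients at Orbifold Points}\label{sec_app}

For manifolds, the next statement is contained in \cite[Lemma 4.2, Corollary A.1 and Proposition B.1]{NT}. We follow the same argument, since we need it for orbifolds.

\begin{prop}\label{prop_quot}
Let $y$ be an orbifold point of $Y$ with $\dim G_y=j$. Near $y$ the set $\Fix(T_y)$ coincides with $Y_j$ and has codimension $2q$, where $q\geq j$. If $q=j$, then $\pi(y)$ is an orbifold point of dimension $n-\dim G$, and for $j\geq1$ its local group contains a reflection.
\end{prop}

\begin{proof}
The equality of $\Fix(T_y)$ and $Y_j$ near $y$ follows from the slice theorem, because $T_y$ is central in $G_0$.

Let $(V,g)$ be an orbifold chart with $0$ over $y$. The locus where the local group does not act freely projects into $S$, so it has codimension at least four. Its complement in a small ball is simply connected. Hence the elements of $G$ that move $y$ only slightly lift to isometries near $0$. The lifts of $G_y$ form a compact group $K$, whose identity component is a $j$-torus $T$. The Lie algebra $\mathfrak g$ lifts to Killing fields, which are $C^{1,\alpha}$ by the Killing equation.

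Choose $C^{2,\alpha}$ coordinates in which $K$ acts orthogonally, and a $K$-invariant splitting $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The fields in $\mathfrak p$ span an invariant $C^{1,\alpha}$ distribution $\mathcal P$ near $0$. Let $D$ be a small disk in the orthogonal complement of $\mathcal P_0$, with the metric
\[
|\xi|_h=\min_{\zeta\in\mathcal P}|\xi+\zeta|_g .
\]
The disk $D$ is a slice. The component of $\xi\in TD$ normal to the orbit of $G$ has the same norm as its component normal to the orbit of $K$ in $(D,h)$. Quotient distances are obtained by integrating these normal components along curves. So $Y/G$ is locally isometric to $(D,h)/K$.

As $T_y$ is central, $T$ acts trivially on $\mathcal P_0$ and effectively on $D$. Write the linear span of $D$ as $\mathbb C^q\oplus W$, where $W$ is the fixed space of $T$. Then $q\geq j$, and the fixed set has codimension $2q$.

Suppose that $q=j$. Then $T$ is the full diagonal torus of $\mathbb C^j$. Let $D'=D\cap(\R^j\oplus W)$, and let $N\leq K$ be its stabilizer. Since $K$ permutes the coordinate planes, $K=TN$, the group $N$ is finite, and $D'/N=D/K$. Give $D'$ the $N$-invariant $C^{1,\alpha}$ metric
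\[
|\xi|_{h'}=\min_{\zeta\in i\R^j}|\xi+\zeta|_h .
\]
Where all the coordinates in $\R^j$ are nonzero, $i\R^j$ is the tangent space of the orbit. Where one of them vanishes, the corresponding circle fixes the point. This forces its imaginary axis to be $h$-orthogonal to $D'$ and to the other imaginary axes. So at every point $|\xi|_{h'}$ is the norm of the component of $\xi$ normal to the orbit. Taking absolute values of the complex coordinates moves any curve in $D$ into $D'$ without changing its projection. Hence $(D',h')/N$ is locally isometric to $Y/G$. The group $N$ contains the $j$ sign changes, which are reflections.
\end{proof}

\begin{thebibliography}{CFG}
\small
\bibitem[An]{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem[AS]{AS} G. Antonelli and G. Sz\'ekelyhidi, \emph{Removability of non-isolated singularities for Einstein metrics and RCD spaces}, arXiv:2609.01464.
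\bibitem[CC1]{CC1} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem[CC2]{CC2} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below II}, J. Differential Geom. 54 (2000).
\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[En]{En} R. Engelking, \emph{Dimension Theory}, North-Holland, 1978.
\bibitem[Fe]{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
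\bibitem[Fu]{Fu} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).
\bibitem[Ha]{Ha} K. Hattori, \emph{The nonuniqueness of the tangent cones at infinity of Ricci-flat manifolds}, Geom. Topol. 21 (2017).
\bibitem[HO]{HO} Y. Huang and T. Ozuch, \emph{Regularity of Einstein 5-manifolds via 4-dimensional gap theorems}, arXiv:2512.21317.
\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.
\bibitem[JKX]{JKX} Z. Jiang, L. Kong and S. Xu, \emph{Convergence of Ricci-limit spaces under bounded Ricci curvature and local covering geometry I}, arXiv:2205.00373.
\bibitem[JN]{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem[KW]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
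\bibitem[LT]{LT} A. Lytchak and G. Thorbergsson, \emph{Curvature explosion in quotients and applications}, J. Differential Geom. 85 (2010).
\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.
\bibitem[NT]{NT} A. Naber and G. Tian, \emph{Geometric structures of collapsing Riemannian manifolds I}, arXiv:0804.2275.
\bibitem[Pa]{Pa} R. Palais, \emph{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961).
\bibitem[Ro]{Ro} X. Rong, \emph{Collapsed manifolds with local Ricci bounded covering geometry}, arXiv:2211.09998.
\bibitem[St]{St} M. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. 80 (1993).
\bibitem[SX]{SX} C. Si and S. Xu, \emph{Gromov-Hausdorff limit of orthonormal frame bundles of non-collapsed manifolds with bounded Ricci curvature}, arXiv:2604.26399.
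\bibitem[Ta]{Ta} M. Taylor, \emph{Existence and regularity of isometries}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem[Wa]{Wa} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.
\end{thebibliography}

\end{document}
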